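\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}

\title{A direct enstrophy cascade for stochastic hyperviscous 2D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a two-dimensional fluid in a periodic channel with free-slip walls, driven by a fixed additive noise and dissipated by a hyperviscosity $\nu(-\Delta)^s$, $s\ge7$. We prove that, as $\nu\to0$, the mean enstrophy flux of every invariant measure through every large wave number stays above a positive constant. The noise is only required to be not purely zonal and to act mainly at large scales; two forced modes are enough. The flux is identified with a defect of compactness in the bounded weak topology of $H^s$, and this defect is estimated by a positive commutator method.
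\end{abstract}
\noindent
{\bf MSC2020}: 60H15, 37L40, 76F55, 35Q31.\\
{\bf Keywords}: two-dimensional turbulence, enstrophy flux, invariant measures, inviscid limit, weak topologies, hyperviscosity.

\section{Introduction}

Kraichnan \cite{Kr} predicted that, in a two-dimensional fluid stirred at large scales, the nonlinearity carries a fixed part of the injected enstrophy to arbitrarily small scales as the dissipation vanishes. For a force which is white in time this is a statement about invariant measures (see \cite{Ku,KS17}). We study it for the vorticity equation
\begin{equation}\label{NS}
d\omega+u\cdot\nabla\omega\ dt+\nu A\omega\ dt=dW,\qquad u=\nabla^\perp\Delta^{-1}\omega ,
\end{equation}
in a periodic channel with free-slip walls. The Wiener process $W$ does not depend on $\nu$. The operator $A$ is a hyperviscosity, as in many simulations of turbulence \cite{BE}. Examples are $A=(-\Delta)^8$ and $A=-\Delta+h(-\Delta)^7$ with any $h>0$.

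Let $P_N$ be the projection on the wave numbers not exceeding $N$. The mean enstrophy flux of an invariant measure $\tilde\mu_\nu$ through the wave number $N$ is
\begin{equation}\label{flux}
\Pi_N(\tilde\mu_\nu)=\int\langle u\cdot\nabla\omega,P_N\omega\rangle\ d\tilde\mu_\nu .
\end{equation}
The problem is to decide whether
\begin{equation}\label{problem}
\liminf_{N\to\infty}\ \liminf_{\nu\to0}\ \Pi_N(\tilde\mu_\nu)>0 .
\end{equation}
It\^o's formula does not answer this question. It gives the total enstrophy dissipation, but not the scales where it takes place, and for some noises there are laminar invariant measures with no flux at all.

Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} derived Kraichnan's flux laws from an unproved hypothesis of weak anomalous dissipation. With a fixed linear damping, the viscous dissipation of enstrophy is known to vanish in the limit \cite{CRa,BF14}. Without damping, Kuksin \cite{Kuk} showed that the rescaled invariant measures accumulate on invariant measures of the Euler equations; see also \cite{KS,GSV}, \cite{La} for the hyperviscous case, and \cite{SW} for a Galerkin model with additional stirring. In Kuksin's limit the enstrophy balance survives only as an inequality, and \eqref{problem} asks whether this inequality is strict. Cascades have been established for a dyadic model \cite{FGV} and for passive scalars \cite{BCG,BBP,CR}. Recent related results concern weakly active scalars at fixed viscosity \cite{ACF} and active scalars with a rough transport noise \cite{GLP}. We know of no earlier proof of \eqref{problem} with the Euler nonlinearity and a fixed additive noise, for any order of the dissipation.

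We prove \eqref{problem} when $A$ is comparable to $(-\Delta)^s$ with $s\ge7$, for every choice of the invariant measures (Theorem \ref{main}). There are two conditions on the noise. It must act on at least one mode which is not a shear flow, and the ratio between the enstrophy and energy inputs must be below the second eigenvalue of $-\Delta$. Neither condition can be dropped. When the lowest mode is strongly forced we also obtain a sharp constant. The ordinary viscosity $s=1$ is not covered and remains open.

We phrase the passage to the limit in terms of an idea of Bessaih and Ferrario \cite{BF}, which builds on \cite{MS}: when an a priori bound gives compactness only in a weak topology, one can still obtain an invariant measure in the limit, provided the dynamics is sequentially continuous for that topology. Here the enstrophy balance gives tightness in the bounded weak topology of $H^s$. The Euler dynamics and its conserved quantities pass to the limit, whereas the dissipation is only lower semicontinuous, and the gap is the flux. We show that the limit measure gives positive mass to a set of shear flows, and that this mass bounds the gap from below. This agrees with the physical picture in which a condensate shears the fluctuations to small scales \cite{BNT}.

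Section 2 fixes the notation and introduces the limit measures. Section 3 is deterministic and provides a quadratic form which increases near the lowest shear flow. In Section 4 we use this form twice, first for the limit measure and then for $\nu>0$. The main theorem is in Section 5.

\section{Preliminaries and assumptions}

\subsection{Mathematical setting}

Let $D=(\mathbb R/2\pi\ell\mathbb Z)\times(0,\pi)$, with any $\ell>0$. The vorticity and the stream function are extended to odd $2\pi$-periodic functions of $y$, and $\nabla^\perp=(-\partial_y,\partial_x)$. For $r\in\mathbb R$, $H^r$ is the space of real distributions
\[
\xi=\sum_{k\in\ell^{-1}\mathbb Z}\ \sum_{n\ge1}\xi^k_n\,e^{\ii kx}\sin ny,\qquad
\|\xi\|_r^2=\sum_{k,n}(k^2+n^2)^r|\xi^k_n|^2<\infty .
\]
We write $H$, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ when $r=0$. The functions $\sin ny$, $\sqrt2\cos kx\sin ny$ and $\sqrt2\sin kx\sin ny$ ($k>0$) form an orthonormal basis $\{e_j\}$ of $H$, with $-\Delta e_j=\lambda_je_j$. We order it so that
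\[
e_1=\sin y,\qquad 1=\lambda_1<\lambda_2=\min(4,1+\ell^{-2})\le\lambda_3\le\dots
\]
We set $\xi_j=\langle\xi,e_j\rangle$. The projection $P_N$ keeps the modes with $\lambda_j\le N^2$, and $P_\infty$ is the identity. A function is \emph{zonal} if it does not depend on $x$; zonal vorticities are shear flows. We always decompose
\[
\xi=a\sin y+z(y)+\rho(x,y),\qquad z=\sum_{n\ge2}z_n\sin ny,
\]
where $\rho$ has zero average in $x$. We shall use the quantities
\[
E=\|\xi\|_{-1}^2,\qquad Q=Q(\xi)=\|\xi\|^2-E=\langle B\xi,\xi\rangle,\qquad Y=\|z\|_s^2+\|\rho\|_s^2,
\]
where $B=1+\Delta^{-1}$. Both $E$ and $Q$ are conserved by the Euler equations, and $Q$ is comparable to $\|z+\rho\|^2$. This is the classical stability argument for the lowest mode (see \cite{Ma}).

Throughout the paper we assume
\begin{equation}\label{ass}
\begin{gathered}
s\ge7,\qquad Ae_j=d_je_j,\qquad c\lambda_j^s\le d_j\le C\lambda_j^s,\\
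W=\sum_j\sigma_j\beta_je_j,\qquad \sup_j\lambda_j|\sigma_j|<\infty,
\end{gathered}
\end{equation}
where the $\beta_j$ are independent standard Wiener processes. We set $\cD(\xi)=\sum_jd_j\xi_j^2$ and
\[
\eta=\frac12\sum_j\sigma_j^2,\qquad
\varepsilon=\frac12\sum_j\frac{\sigma_j^2}{\lambda_j},\qquad
\eta_*=\frac12\sum_{e_j\text{ not zonal}}\Big(1-\frac1{\lambda_j}\Big)\sigma_j^2 .
\]
Thus $\eta$ and $\varepsilon$ are the enstrophy and energy inputs. The letters $c,C$ denote positive constants which never depend on $\nu$ or on the invariant measure.

\subsection{The bounded weak topology of $H^s$}

A function on $H^s$ is continuous for the bounded weak topology if and only if it is sequentially weakly continuous (see \cite{BF}). We denote this class by $SC$. It contains every continuous function on $H^6$.

\begin{lemma}\label{compact}
Let $\mu_i$ be probability measures with $\sup_i\int\|\xi\|_s^2\,d\mu_i<\infty$. Then there are a subsequence and a probability measure $\mu$ on $H^s$ such that $\int\phi\,d\mu_i\to\int\phi\,d\mu$ for all bounded $\phi\in SC$.
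\end{lemma}
\begin{proof}
The ball $\{\|\xi\|_s\le R\}$ is compact in $H^6$, and on it the topology of $H^6$ is the weak topology. Its complement has $\mu_i$-measure at most $CR^{-2}$. By Prokhorov's theorem a subsequence converges narrowly on $H^6$ to a measure $\mu$, which obeys the same bound. The restriction of $\phi$ to the ball has a continuous extension to $H^6$ bounded by $\sup|\phi|$. We pass to the limit with this extension and let $R\to\infty$.
\end{proof}

\subsection{Invariant measures and their inviscid limits}

If $\omega$ solves \eqref{NS}, then $\xi(t)=\sqrt\nu\,\omega(t/\nu)$ solves
\begin{equation}\label{resc}
d\xi+\alpha^{-1}u\cdot\nabla\xi\ dt+A\xi\ dt=dW,\qquad \alpha=\nu^{3/2},
\end{equation}
with a new Wiener process of the same law. From now on $u=\nabla^\perp\Delta^{-1}\xi$. The invariant measures $\mu_\nu$ of \eqref{resc} are the images of the $\tilde\mu_\nu$ under $\omega\mapsto\sqrt\nu\,\omega$. The generator is $\alpha^{-1}\cE+\cL$, where
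\[
\cE F(\xi)=-F'(\xi)[u\cdot\nabla\xi],\qquad
\cL F=\sum_j\Big(\frac{\sigma_j^2}2\,\partial_j^2F-d_j\xi_j\,\partial_jF\Big).
\]
With $\Gamma(F)=\sum_j\sigma_j^2(\partial_jF)^2$ we have $\cL h(F)=h'(F)\cL F+\frac12h''(F)\Gamma(F)$.

We call $F$ \emph{admissible} if it is a $C^2$ function, with derivatives of polynomial growth, of finitely many coordinates $\xi_j$ and quadratic forms $\langle O\xi,\xi\rangle$, with $O$ symmetric and bounded on $H$ and on $H^s$.

\begin{theorem}\label{known}
Equation \eqref{resc} defines a Markov process in $H$ with continuous paths, locally square integrable in $H^s$. It has at least one invariant measure. Every invariant measure $\mu_\nu$ satisfies
\begin{equation}\label{mom}
\int\cD(\xi)\,d\mu_\nu=\eta,\qquad \int(1+\|\xi\|)^m\|\xi\|_s^2\,d\mu_\nu\le C_m\quad(m\ge0),
\end{equation}
and, for every admissible $F$,
\begin{equation}\label{stat}
\int(\cE F+\alpha\cL F)\,d\mu_\nu=0 .
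\end{equation}
\end{theorem}

These facts are standard. The proofs in \cite[Chapter 2]{KS} are written for $s=1$ and apply to the stronger dissipation \eqref{ass}; see also \cite{La}. The bounds \eqref{mom} come from It\^o's formula for the powers of $\|\xi\|^2$, where $\alpha$ does not appear. It\^o's formula for $\langle O\xi,\xi\rangle$ follows from the one for $\langle OP_N\xi,P_N\xi\rangle$, since the drift is locally square integrable in $H^{-s}$. All the terms in \eqref{stat} are integrable by \eqref{mom}.

Taking $F=\frac12\|P_N\xi\|^2$ in \eqref{stat} we get
\begin{equation}\label{flux2}
\Pi_N(\tilde\mu_\nu)=\frac12\sum_{\lambda_j\le N^2}\sigma_j^2-\int\cD(P_N\xi)\,d\mu_\nu .
\end{equation}

A \emph{limit measure} is a limit $\mu$, in the sense of Lemma \ref{compact}, of invariant measures $\mu_\nu$ along a sequence $\nu\to0$. By \eqref{mom}, the convergence extends to the functions in $SC$ which are bounded by a power of $1+\|\xi\|$. Since $\cD(\xi)=\sup_N\cD(P_N\xi)$, the \emph{defect}
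\[
\Pi(\mu)=\eta-\int\cD(\xi)\,d\mu
\]
is non negative. Limit measures are stationary for the Euler equations in the following sense.

\begin{proposition}\label{liouville}
Let $\mu$ be a limit measure. Let $F\in C^1(H^6)$ be bounded with bounded derivative, and let $\Theta$ be a bounded Borel function of $(E,Q)$. Then $\int\Theta\,\cE F\,d\mu=0$.
\end{proposition}
\begin{proof}
Since $\|u\cdot\nabla\xi\|_6\le C\|\xi\|_7^2$, the function $\cE F$ is $\mu$-integrable.

Let first $\Theta=1$ and $F=\varphi(P_N\xi)$ with $\varphi\in C_c^\infty$. Then $\cL F$ is bounded, $\cE F\in SC$ and $|\cE F|\le C\|\xi\|^2$. So we can let $\nu\to0$ in \eqref{stat}. By truncation and mollification, the identity extends to bounded $\varphi\in C^1$ with bounded gradient. For a general $F$ we apply it to $F\circ P_N$ and use dominated convergence.

If $\Theta\in C^1_c(\mathbb R^2)$, we can replace $F$ by $\Theta F$, and $\cE(\Theta F)=\Theta\,\cE F$. Hence the image of the finite signed measure $\cE F\,d\mu$ under $(E,Q)$ is zero.
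\end{proof}

\section{A positive commutator near the lowest shear flow}

We construct a bounded quadratic form in $\rho$ which increases along the linearized flow, in the spirit of Mourre's method \cite{Mo}. Unbounded forms of a similar kind were used for the Kolmogorov flow in \cite{BW,WZ}. Boundedness is essential here, because the dissipation acting on the form must be controlled by $\cD$. The constants in this section do not depend on the noise.

Set $f=B\rho$, $\phi=\Delta^{-1}\rho$ and $v=\nabla^\perp\phi$. Since $u\cdot\nabla\xi=u\cdot\nabla B\xi$ and $Be_1=0$, we have
\begin{equation}\label{split}
u\cdot\nabla\xi=(a\cos y+V)\,\partial_xf+J\,\partial_x\phi+v\cdot\nabla f ,
\end{equation}
where $v\cdot\nabla f=v\cdot\nabla\rho$ and
\[
V=\sum_{j\ge2}\frac{z_j}j\cos jy,\qquad J=\sum_{j\ge2}\Big(j-\frac1j\Big)z_j\cos jy .
\]

\subsection{One horizontal mode}

Fix $k\ge1/\ell$. In this subsection $f=(f_n)_{n\ge1}$ is a complex square summable sequence, extended to an odd sequence on $\mathbb Z$, and $(f,h)=\sum_{n\ge1}f_n\bar h_n$. For $n\in\mathbb Z$ let $\langle n\rangle=\max(1,|n|)$, $\Lambda_n=k^2+\langle n\rangle^2$ and
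\[
b_n=1-\frac1{\Lambda_n},\qquad \gamma_n=\frac1{\Lambda_n-1},\qquad w_n=\frac1{\langle n\rangle^4}+\frac{\langle n\rangle}{\Lambda_n^2}.
\]
For $n\ge0$ let $m_n=\sum_{l=1}^n(l^2b_l)^{-1}$ and $m_{-n-1}=-m_n$. With constants depending only on $\ell$, we have $c\le b_n\le1$ for all $n$, $1\le m_n\le C$ for $n\ge1$, and
\begin{equation}\label{symb}
\begin{gathered}
\gamma_n+w_n+|m_{n+1}-m_n|\le C\langle n\rangle^{-2},\\
|b_{n+1}-b_n|+|\gamma_{n+1}-\gamma_n|\le Cw_n,\qquad w_{n+l}\le(1+|l|)^4w_n .
\end{gathered}
\end{equation}
Let $B$ and $G$ be the multiplications by $b_n$ and $\gamma_n$, and let
\[
(T_jf)_n=\tfrac12(f_{n-j}+f_{n+j}),\qquad (Mf)_n=\tfrac\ii2(m_nf_{n+1}-m_{n-1}f_{n-1}).
\]
These operators are bounded and symmetric, and $T_j$ represents the multiplication by $\cos jy$. We introduce the norms
\[
|f|_w^2=\sum_{n\in\mathbb Z}w_n|f_n|^2,\qquad
[f]^2=|f|_w^2+\sum_{n\in\mathbb Z}\langle n\rangle^{-2}|f_{n+1}-f_{n-1}|^2 .
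\]
For both of them $T_j$ has norm at most $(1+j)^2$. Given a bounded operator $L$, the derivative of $(Mf,f)$ along $\dot f=-\ii BLf$ is
\begin{equation}\label{K}
\cK[L]=2\re(-\ii Lf,BMf)=\re\sum_{n\ge1}b_n(Lf)_n\big(m_{n-1}\bar f_{n-1}-m_n\bar f_{n+1}\big).
\end{equation}

\begin{lemma}\label{comm}
With constants depending only on $\ell$, and for all $j\ge2$,
\begin{gather}
c[f]^2\le\cK[T_1]\le C[f]^2,\label{c1}\\
|\cK[T_j]|\le Cj^6[f]^2,\label{c2}\\
|\cK[T_jG]|+|\re(\ii T_jGf,f)|\le Cj^4[f]^2.\label{c3}
\end{gather}
\end{lemma}
\begin{proof}
{\bf Step 1.} Since $b_n(m_n-m_{n-1})=n^{-2}$, formula \eqref{K} gives
\[
\begin{split}
2\cK[T_1]={}&\sum_{n\ge1}\big[m_n(b_{n+1}-b_n)+m_{n-1}(b_n-b_{n-1})\big]|f_n|^2\\
&+\sum_{n\ge1}n^{-2}\big(|f_n|^2-\re f_{n-1}\bar f_{n+1}\big).
\end{split}
\]
We have $b_{n+1}-b_n=(2n+1)/(\Lambda_n\Lambda_{n+1})$ for $n\ge1$, so the first sum is comparable to $\sum n\Lambda_n^{-2}|f_n|^2$. Set $h_n=f_n/n$ and $q_n=1-n^{-2}$ for $n\ge1$, and $q_0=0$. The second sum equals
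\[
\frac12\sum_{n\ge2}q_n|h_{n+1}-h_{n-1}|^2+\sum_{n\ge1}\Big(1-\frac{q_{n-1}+q_{n+1}}2\Big)|h_n|^2 .
\]
The last coefficient is comparable to $n^{-2}$, and
\[
h_{n+1}-h_{n-1}=\frac{f_{n+1}-f_{n-1}}{n+1}-\frac{2f_{n-1}}{n^2-1}.
\]
Hence the second sum is comparable to $\sum_{n\ge1}\big(n^{-2}|f_{n+1}-f_{n-1}|^2+n^{-4}|f_n|^2\big)$. This proves \eqref{c1}.

{\bf Step 2.} Write $BM=S+S'$ with $S=\frac12(BM+MB)$. The matrix $S'=\frac12(BM-MB)$ is tridiagonal, with entries $O(w_n)$ in the $n$-th row. Therefore, with $K_j=\ii(T_jS-ST_j)$,
\begin{equation}\label{KK}
\big|\cK[T_j]-(K_jf,f)\big|\le C|T_jf|_w|f|_w\le Cj^2[f]^2\qquad(j\ge1).
\end{equation}
By \eqref{c1} and polarization, $|(K_1f,h)|\le C[f][h]$. The identity $T_{j+1}+T_{j-1}=2T_1T_j$ gives
\[
K_{j+1}+K_{j-1}=2T_1K_j+2K_1T_j,\qquad K_0=0 .
\]
Let $U_m=\sum_{l=0}^mT_{|m-2l|}$ and $U_{-1}=0$, so that $U_{m+1}+U_{m-1}=2T_1U_m$ for $m\ge0$. By induction,
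\[
K_j=U_{j-1}K_1+2\sum_{l=1}^{j-1}U_{j-1-l}K_1T_l .
\]
The operator $U_m$ is symmetric and $[U_mf]\le(1+m)^3[f]$. Hence $|(K_jf,f)|\le Cj^6[f]^2$, and \eqref{c2} follows from \eqref{KK}.

{\bf Step 3.} The summand in \eqref{K} is even in $n$. Summing over $\mathbb Z$ and shifting the indices, we find
\[
\cK[T_jG]=\frac14\sum_{n\in\mathbb Z}\big(t_n^+\re f_n\bar f_{n+j+1}+t_n^-\re f_n\bar f_{n+j-1}\big),
\]
where
\[
\begin{split}
t_n^+&=b_{n+1}m_n\gamma_{n+j+1}-b_{n+j}m_{n+j}\gamma_n,\\
t_n^-&=b_{n+j}m_{n+j-1}\gamma_n-b_{n-1}m_{n-1}\gamma_{n+j-1}.
\end{split}
\]
In the same way,
\[
\re(\ii T_jGf,f)=\frac14\sum_{n\in\mathbb Z}(\gamma_{n+j}-\gamma_n)\re(\ii f_{n+j}\bar f_n).
\]
If $|n|>4j$, all the indices involved are comparable to $n$, and by \eqref{symb} the three coefficients are bounded by $Cjw_n$. These terms contribute at most $Cj|f|_w^2$. If $|n|\le4j$, the coefficients are bounded by $C$, and these terms contribute at most $C\sum_{|n|\le6j}|f_n|^2\le Cj^4|f|_w^2$. This proves \eqref{c3}.
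\end{proof}

\subsection{The test function}

We return to $f=B\rho$, with horizontal modes $f^k=(f^k_n)_n$. We write $M_k$ and $[\cdot]_k$ to display the dependence on $k$. For $\tau>0$ we define
\[
\Phi(\rho)=\sum_{k>0}(M_kf^k,f^k),\qquad X=Q(\rho)+\tau\operatorname{sign}(a)\,\Phi(\rho).
\]
The form $\Phi$ has bounded coefficients and couples only neighbouring values of $n$. So its operator is bounded on every $H^r$, and $\Phi(e_j)=0$ for all $j$. We fix $\tau_0\in(0,1]$ such that $c\|\rho\|^2\le X\le C\|\rho\|^2$ for all $\tau\le\tau_0$.

\begin{proposition}\label{mono}
For every $\tau\in(0,\tau_0]$ there is $\delta=\delta(\tau)\in(0,1)$ with the following property. If $1\le N\le\infty$, $\xi\in H^s$ and $\|P_Nz\|_6<\delta|a|$, then
\[
\cE X\ge c\tau|a|\,\|\rho\|_{-2}^2-C\|\rho\|^2\|\rho\|_2-CN^{-5}\|z\|_s\|\rho\|\,\|\rho\|_1 .
\]
\end{proposition}
\begin{proof}
We add the contributions of the terms in \eqref{split}. The last term contributes at most
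\[
C\|\rho\|\,\|v\|_{L^4}\|\nabla\rho\|_{L^4}\le C\|\rho\|^2\|\rho\|_2 .
\]
The functions $V$ and $J$ are linear in $z$. Their parts coming from $z-P_Nz$ are bounded pointwise by $C\|z-P_Nz\|_2\le CN^{-5}\|z\|_s$. This gives the last term of the statement.

So we may drop $v\cdot\nabla f$ and replace $z$ by $P_Nz$. Since $\phi^k=-Gf^k$, what remains of the Euler vector field is
\[
\dot f^k=-\ii kB\Big(aT_1+\sum_{2\le j\le N}\frac{z_j}jT_j-\sum_{2\le j\le N}\Big(j-\frac1j\Big)z_jT_jG\Big)f^k .
\]
Let $\mathcal P=\sum_{k>0}k[f^k]_k^2$, so that $c\|\rho\|_{-2}^2\le\mathcal P\le C\|\rho\|_1^2$. Note that $\sum_{j\le N}j^5|z_j|\le C\|P_Nz\|_6$. Only the operators $T_jG$ contribute to the derivative of $Q(\rho)=2\sum_{k>0}(B^{-1}f^k,f^k)$, because the $T_j$ are symmetric. By \eqref{c3}, this derivative is bounded by $C\|P_Nz\|_6\mathcal P$. By \eqref{c1}--\eqref{c3}, the derivative of $\operatorname{sign}(a)\Phi$ is at least $(c|a|-C\|P_Nz\|_6)\mathcal P$. We take for $\delta$ a small multiple of $\tau$.
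\end{proof}

Fix $\tau$ and $\delta=\delta(\tau)$, and let $\theta=2/s$. Interpolation between $H^{-2}$ and $H^s$ gives
\begin{equation}\label{interp}
\|\rho\|_{-2}^2\ge cX^{1+\theta}\|\rho\|_s^{-2\theta}\qquad(\rho\ne0).
\end{equation}
Thus $-X^{-\theta}$ increases at a rate bounded from below as long as $\|\rho\|_s$ is small. Our test function is a regularized and localized version of $-X^{-\theta}$.

Let $\chi:\mathbb R\times[0,\infty)\to[0,1]$ be smooth, with compact support in $\{(a,q):a>0,\ q<\delta^2a^2\}$. Let $p:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $r,\kappa\in(0,1]$ and $1\le N\le\infty$ we define
\begin{equation}\label{F}
F=\chi_N\,g(X),\qquad \chi_N=\chi(|a|,\|P_Nz\|_6^2),\qquad
g(X)=-\int_X^\infty\frac{p(t/r)\,dt}{t^{1+\theta}+\kappa^{1+\theta}} .
\end{equation}
Since $\chi$ vanishes near $a=0$, the factor $\operatorname{sign}(a)$ causes no singularity. The function $F$ is admissible when $N<\infty$. For $N=\infty$ it satisfies the assumptions of Proposition \ref{liouville}.

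\begin{lemma}\label{test}
There are $c,C$, depending on $\tau$ and $\chi$ but not on $r,\kappa,N$, such that on $H^s$
\[
\begin{split}
\cE F\ge{}& c\,\chi_N\,g'(X)\|\rho\|_{-2}^2-C\,1_{\{X\le r\}}X^{1/14}(1+\|\rho\|_s^2)\\
&-CN^{-5}\kappa^{-5/14}(1+\|\xi\|_s^2).
\end{split}
\]
\end{lemma}
\begin{proof}
We have $\cE F=\chi_Ng'(X)\,\cE X+g(X)\,\cE\chi_N$. The functions $g$ and $g'$ vanish for $X\ge r$, and
\begin{equation}\label{g}
|g(X)|\le C(X+\kappa)^{-\theta},\qquad 0\le g'(X)\le C(X+\kappa)^{-1-\theta}.
\end{equation}
On the support of $\chi_N$, $|a|$ is bounded from below and Proposition \ref{mono} applies. This gives the first term. For the two errors we use $\|\rho\|_m\le\|\rho\|^{1-m/s}\|\rho\|_s^{m/s}$:
\[
g'(X)\|\rho\|^2\|\rho\|_2\le CX^{\frac12-\frac3s}\|\rho\|_s^{2/s},\qquad
g'(X)\|\rho\|\,\|\rho\|_1\le C\kappa^{-\frac5{2s}}\|\rho\|_s^{1/s}.
\]

Next we estimate $\cE\chi_N$. Regard the horizontal modes as periodic functions of $y$. By \eqref{split}, the zonal part of $u\cdot\nabla\xi$ is $\partial_y\sum_k\ii k\,\phi^k\overline{\rho^k}$. Its $H^6$ norm is at most
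\[
C\sum_k|k|\big(\|\phi^k\|_{H^1}\|\rho^k\|_{H^7}+\|\phi^k\|_{H^8}\|\rho^k\|_{L^2}\big)\le C\|\rho\|\,\|\rho\|_7 ,
\]
because $|k|\,\|\phi^k\|_{H^{m+1}}\le C\|\rho^k\|_{H^m}$. As $\chi$ has compact support,
\[
|g(X)\,\cE\chi_N|\le C|g(X)|\,\|\rho\|\,\|\rho\|_7\le CX^{1-\frac{11}{2s}}\|\rho\|_s^{7/s}.
\]
For $s\ge7$ we have $\frac12-\frac3s\ge\frac1{14}$, $1-\frac{11}{2s}\ge\frac1{14}$ and $\frac5{2s}\le\frac5{14}$. Since we may assume $X\le r\le1$, the lemma follows.
\end{proof}

\section{Shear flows and limit measures}

For $\tau\in(0,\tau_0]$ we consider the cone of shear flows
\[
\cS_\tau=\{\xi\in H^s:\ \rho=0,\ \|z\|_6<\delta(\tau)|a|\}.
\]
The first result says that a limit measure which is close to the lowest mode on average is mostly carried by exact shear flows. It is a statistical counterpart of the rigidity theorems for steady states and travelling waves in \cite{LZ,CEW}.

\begin{proposition}\label{rigid}
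There is a constant $C_\tau$, independent of the noise, such that
\[
\int_{H^s\setminus\cS_\tau}\Theta\,E\ d\mu\le C_\tau\int\Theta\,Y\ d\mu
\]
for every limit measure $\mu$ and every bounded Borel function $\Theta\ge0$ of $(E,Q)$.
\end{proposition}
\begin{proof}
For $l\in\mathbb Z$, let $\pi$ be the image of $1_{\{4^l\le E<4^{l+1}\}}\Theta\,d\mu$ under $\xi\mapsto2^{-l}\xi$. This finite measure is carried by $\{1\le E<4\}$. It is enough to prove
\begin{equation}\label{pi}
\pi(H^s\setminus\cS_\tau)\le C\int Y\,d\pi .
\end{equation}
Indeed $\cS_\tau$ is a cone, so we can then multiply by $4^{l+1}$ and sum over $l$.

Take $F$ as in \eqref{F}, with $r=1$, $N=\infty$ and $\chi=1$ on $[\frac12,2]\times[0,\delta^2/16]$. By Proposition \ref{liouville} and the homogeneity of the Euler vector field, $\int\cE F\,d\pi=0$. We apply Lemma \ref{test} and \eqref{interp}, and let $\kappa\to0$ by monotone convergence. We obtain
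\[
\int_{\{\rho\ne0\}}\chi_\infty\,p(X)\,\|\rho\|_s^{-2\theta}\,d\pi\le C'\int_{\{\rho\ne0\}}(1+Y)\,d\pi .
\]
Let $\mathcal G=\{1\le E<4,\ Y\le Y_0\}$, with $Y_0\in(0,1)$ small in terms of $\tau$. On $\mathcal G$ we have $\frac12\le|a|\le2$, $\|z\|_6\le\delta/4$ and $X\le\frac12$. So $\chi_\infty p(X)=1$ on $\mathcal G$, and $\mathcal G\setminus\cS_\tau=\mathcal G\cap\{\rho\ne0\}$. Therefore
\[
Y_0^{-\theta}\,\pi(\mathcal G\setminus\cS_\tau)\le2C'\,\pi(\mathcal G\setminus\cS_\tau)+C'(1+Y_0^{-1})\int Y\,d\pi .
\]
We choose $Y_0$ so that also $Y_0^{-\theta}\ge2C'+1$. Since $\pi(Y>Y_0)\le Y_0^{-1}\int Y\,d\pi$, we get \eqref{pi}.
\end{proof}

The second result says that the noise acting on these shear flows produces a defect.

\begin{proposition}\label{loss}
There is a constant $C_0$, independent of $\tau$ and of the noise, such that every limit measure satisfies
\[
\eta_*\,\mu(\cS_\tau)\le(1+C_0\tau)\,\Pi(\mu).
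\]
\end{proposition}
\begin{proof}
We may assume $\eta_*>0$. Let $\mu_\nu\to\mu$ along a sequence. We fix $\chi$ and $r$, and use \eqref{stat} with the function \eqref{F}, where
\[
\zeta\kappa^{1+\theta}=\alpha,\qquad N=\kappa^{-1/13}.
\]
The constant $\zeta>0$ will be chosen in Step 2, independently of $\nu$ and $r$. As $\nu\to0$ we have $\kappa\to0$, $N^{-5}\kappa^{-5/14}\to0$ and $\kappa N^{12}\to0$.

{\bf Step 1.} The function $\chi_N$ depends only on the zonal coordinates. Where $a\ne0$, $X$ depends locally only on the other ones. Hence
\[
\cL F=\chi_Ng'(X)\,\cL X+\tfrac12\chi_Ng''(X)\,\Gamma(X)+g(X)\,\cL\chi_N .
\]
Since $\Phi(e_j)=0$ and the operator of $\Phi$ is bounded on $H^s$,
\[
\cL X\ge2\Psi,\qquad \Psi:=\eta_*-(1+C_0\tau)\cD(\rho).
\]
The same operator is bounded on $H^{-2}$, so \eqref{ass} gives $\Gamma(X)\le C\|\rho\|_{-2}^2$. Moreover $|g''(X)|\le C\kappa^{-1}g'(X)+C_r1_{\{X\le r\}}$. Thus
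\[
\alpha|g''(X)|\,\Gamma(X)\le C\zeta\kappa^\theta g'(X)\|\rho\|_{-2}^2+C_r\alpha .
\]
For small $\nu$, the first term on the right is absorbed by one half of the positive term in Lemma \ref{test}. Finally $|\cL\chi_N|\le CN^{12}(1+\|\xi\|_s^2)$, and $\alpha|g|\le C\zeta\kappa$ by \eqref{g}. Collecting these bounds we get
\begin{equation}\label{main-ineq}
\begin{split}
\cE F+\alpha\cL F\ge{}&\chi_N\,g'(X)\big(c\|\rho\|_{-2}^2+2\alpha\Psi\big)\\
&-\big(Cr^{1/14}+o(1)\big)(1+\|\xi\|_s^2).
\end{split}
\end{equation}
Here $c,C$ do not depend on $r$ and $\zeta$, and $o(1)\to0$ as $\nu\to0$, uniformly in $\xi$.

{\bf Step 2.} If $\Psi>0$, then $\cD(\rho)<\eta_*$ and \eqref{interp} gives
\[
\|\rho\|_{-2}^2\ge c'\eta_*^{-\theta}X^{1+\theta}\ge c'\eta_*^{-1-\theta}X^{1+\theta}\Psi .
\]
If $\Psi\le0$, the inequality between the outer terms is trivial. We choose $2\zeta=cc'\eta_*^{-1-\theta}$. Then
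\[
g'(X)\big(c\|\rho\|_{-2}^2+2\alpha\Psi\big)\ge2\zeta\,g'(X)(X^{1+\theta}+\kappa^{1+\theta})\Psi=2\zeta\,p(X/r)\Psi .
\]
We integrate \eqref{main-ineq} and use \eqref{mom} and \eqref{stat}:
\begin{equation}\label{balance}
\begin{split}
\eta_*\int\chi_N\,p(X/r)\,d\mu_\nu\le{}&(1+C_0\tau)\int_{\{X\le r\}}\cD(\rho)\,d\mu_\nu\\
&+Cr^{1/14}+o(1).
\end{split}
\end{equation}

{\bf Step 3.} We have $|\chi_N-\chi_\infty|\le CN^{-2}\|z\|_s^2$, and $\chi_\infty p(X/r)$ is a bounded function in $SC$. So the integral on the left of \eqref{balance} converges to $\int\chi_\infty p(X/r)\,d\mu\ge\int_{\{\rho=0\}}\chi_\infty\,d\mu$.

Fix a wave number $K$. On $\{X\le r\}$ we have $\cD(\rho)\le C_Kr+\cD(\xi)-\cD(P_K\xi)$. Letting $\nu\to0$ and then $r\to0$ in \eqref{balance}, we obtain from \eqref{mom}
\[
\eta_*\int_{\{\rho=0\}}\chi_\infty\,d\mu\le(1+C_0\tau)\Big(\eta-\int\cD(P_K\xi)\,d\mu\Big).
\]
We let $K\to\infty$. Finally we let $\chi$ increase to the indicator function of $\{a>0,\ q<\delta^2a^2\}$.
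\end{proof}

\section{Enstrophy flux}

We now state the main result.

\begin{theorem}\label{main}
Assume \eqref{ass} and
\begin{equation}\label{hyp}
\eta_*>0,\qquad \eta<\lambda_2\,\varepsilon .
\end{equation}
i) There is $\Pi_*>0$ such that every limit measure satisfies $\Pi(\mu)\ge\Pi_*$. For every choice of invariant measures $\tilde\mu_\nu$ of \eqref{NS} and every $N\ge1$,
\begin{equation}\label{lower}
\liminf_{\nu\to0}\Pi_N(\tilde\mu_\nu)\ge\Pi_*-\frac12\sum_{\lambda_j>N^2}\sigma_j^2 .
\end{equation}
In particular \eqref{problem} holds.
\\
ii) If the $\sigma_j$ with $j\ge2$ are fixed, then $\Pi_*$ can be chosen so that $\Pi_*\to\eta_*$ as $|\sigma_1|\to\infty$.
\\
iii) For all $\nu$ and $N$ we have $\Pi_N(\tilde\mu_\nu)\le\eta-\varepsilon+\eta N^{-2}$. If $e_1$ is the only forced zonal mode, then $\eta_*=\eta-\varepsilon$, so the constant in ii) is optimal.
\end{theorem}
\begin{proof}
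We use two estimates in probability, Propositions \ref{reach} and \ref{small}, which are proved in the next subsection. We also use that
\begin{equation}\label{LQ}
\cL Q=2(\eta-\varepsilon)-2\sum_jd_j(1-\lambda_j^{-1})\xi_j^2\le2(\eta-\varepsilon)-cY .
\end{equation}

i) Take $\tau=\tau_0$. For $K\ge1$ let $h$ be smooth and convex, with $h'=0$ on $(-\infty,K]$ and $h'=1$ on $[K+1,\infty)$. Set $\Theta=h'(E-KQ)$. Since $\cE h(E-KQ)=0$ and $h''\ge0$, formula \eqref{stat} gives $\int\Theta\,\cL(E-KQ)\,d\mu_\nu\le0$. By \eqref{LQ},
\[
\cL(E-KQ)\ge-2d_1E-CY+cKY-2K\eta .
\]
We have $E\ge K$ where $\Theta\ne0$. So for large $K$
\[
\int\Theta\,Y\,d\mu_\nu\le\frac CK\int\Theta\,E\,d\mu_\nu ,
\]
with $C$ independent of $K$. The same inequality holds for every limit measure $\mu$, because $Y$ is an increasing limit of continuous quadratic forms on $H$. We fix $K$ so large that $C_\tau C/K\le\frac12$. Propositions \ref{rigid} and \ref{reach} give
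\[
\int_{\cS_\tau}E\,d\mu\ge\frac12\int\Theta\,E\,d\mu\ge\frac12\,\mu(E-KQ\ge K+1)\ge\frac{c_K}2 .
\]
Since $\int E^2d\mu\le C$, the Cauchy-Schwarz inequality gives $\mu(\cS_\tau)\ge c$, uniformly in $\mu$. Then $\Pi(\mu)\ge\Pi_*>0$ by Proposition \ref{loss}.

Given $N$, take a sequence $\nu\to0$ realizing the lower limit in \eqref{lower}, and extract a limit measure $\mu$ by Lemma \ref{compact}. Then
\[
\int\cD(P_N\xi)\,d\mu_\nu\to\int\cD(P_N\xi)\,d\mu\le\eta-\Pi_* ,
\]
and \eqref{lower} follows from \eqref{flux2}.

ii) The number $\eta-\varepsilon$ does not depend on $\sigma_1$. So \eqref{stat} and \eqref{LQ} give $\int Y\,d\mu\le C$, uniformly in $\sigma_1$. By Proposition \ref{rigid} with $\Theta=1$ and Proposition \ref{small}, for $|\sigma_1|\ge1$ and $R\ge1$,
\[
\mu(H^s\setminus\cS_\tau)\le\frac{CC_\tau}R+\frac{C\sqrt R}{|\sigma_1|}.
\]
We take $R=|\sigma_1|$. Then $\mu(\cS_\tau)\to1$ as $|\sigma_1|\to\infty$, uniformly in $\mu$. We apply Proposition \ref{loss} and let $\tau\to0$.

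iii) Formula \eqref{stat} with $F=E$ gives $\int\sum_jd_j\lambda_j^{-1}\xi_j^2\,d\mu_\nu=\varepsilon$. By \eqref{mom}, the modes with $\lambda_j>N^2$ contribute at most $\eta N^{-2}$. Hence $\int\cD(P_N\xi)\,d\mu_\nu\ge\varepsilon-\eta N^{-2}$, and we conclude by \eqref{flux2}.
\end{proof}

\begin{remark}
a) A diagonal argument in \eqref{lower} gives an inertial range: there are $N_0$ and $N_\nu\to\infty$ such that $\Pi_N(\tilde\mu_\nu)\ge\Pi_*/2$ for $N_0\le N\le N_\nu$.
\\
b) Neither condition in \eqref{hyp} can be dropped. If $\eta_*=0$, the noise is zonal and the Gaussian invariant measure of the linear equation is invariant for \eqref{NS}, with zero flux. Next let $\ell\ge1/\sqrt3$ and
\[
W=\sigma_1\beta_1\sin y+\sigma_2\beta_2\sqrt2\cos(x/\ell)\sin y,\qquad\sigma_2\ne0 .
\]
If $\sigma_1=0$, then $\eta=\lambda_2\varepsilon$ and the Gaussian measure is again invariant, with zero flux. If $\sigma_1\ne0$, however small, then \eqref{hyp} holds and the flux is positive.
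\\
c) By odd extension, the theorem applies on every rectangular torus to the noises and the invariant measures which are odd in $y$. It says nothing about other measures on the torus, nor about the shape of the spectrum.
\\
d) The bound $s\ge7$ has not been optimized. However, $s=1$ seems to need a different argument. Near the Couette flow there are non-shear steady states whose vorticity is arbitrarily close in $H^r$ for $r<3/2$ \cite{LZ}, so we do not expect the proof of Proposition \ref{rigid} to extend to that range.
\end{remark}

\subsection{Estimates in probability}

The following two results use only the conserved quantities $E$ and $Q$. The first one is the only place where the condition $\eta<\lambda_2\varepsilon$ is needed.

\begin{proposition}\label{reach}
Assume $\eta<\lambda_2\varepsilon$. For every $K\ge1$ there is $c_K>0$ such that $\mu(E-KQ\ge K+1)\ge c_K$ for all limit measures $\mu$.
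\end{proposition}
\begin{proof}
Let $\iota=\lambda_2\varepsilon-\eta>0$. In the form
\[
\lambda_2E-\|\xi\|^2=\sum_j\Big(\frac{\lambda_2}{\lambda_j}-1\Big)\xi_j^2
\]
only the first coefficient is positive. Hence $\sigma_1\ne0$, and $\cL(\lambda_2E-\|\xi\|^2)\ge2\iota-C_1a^2$. By \eqref{LQ}, $Q\le Y$ and $\Gamma(Q)\le CQ$, we have $\cL Q^2\le CQ-cQ^2\le C_2$. Set
\[
Z=\lambda_2E-\|\xi\|^2-\frac\iota{C_2}Q^2 .
\]
Then $\cE Z=0$ and $\cL Z\ge\iota-C_1a^2$. Since $Q$ does not depend on $a$, we have $\partial_1Z=2(\lambda_2-1)a$ and so $\Gamma(Z)\ge c_1a^2$.

Given $R>0$, let $h$ be a convex $C^2$ function with $h',h''$ bounded and $h(t)=\exp(2C_1t/c_1)$ for $t\le R$. On $\{Z\le R\}$ the It\^o correction compensates the term $-C_1a^2h'(Z)$. Therefore
\[
0=\int\cL h(Z)\,d\mu_\nu\ge\iota\int h'(Z)\,d\mu_\nu-C_1\sup h'\int_{\{Z>R\}}a^2\,d\mu_\nu .
\]
By \eqref{mom}, the laws of $Z$ are tight and $\int a^4d\mu_\nu\le C$. As $h'$ is positive and continuous, the first integral on the right is bounded from below, uniformly in $\mu_\nu$. By the Cauchy-Schwarz inequality, $\mu_\nu(Z\ge R)\ge c(R)>0$. The set $\{Z\ge R\}$ is closed in $H^6$, so $\mu(Z\ge R)\ge c(R)$ as well.

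On this set $\lambda_2E\ge R+\iota Q^2/C_2$. If $R$ is large in terms of $K$, this implies $E-KQ\ge K+1$.
\end{proof}

\begin{proposition}\label{small}
Let the $\sigma_j$ with $j\ge2$ be fixed. There is $C$ such that $\mu(E<R)\le C\sqrt R/|\sigma_1|$ for all $|\sigma_1|\ge1$, all $R\ge1$ and all limit measures $\mu$.
\end{proposition}
\begin{proof}
The function $F=\sqrt{E+R}$ is admissible and convex, and $\cE F=0$. Moreover $\partial_1^2F=(E+R-a^2)F^{-3}\ge RF^{-3}$. Hence
\[
\cL F\ge\frac{\sigma_1^2R}{2F^3}-d_1|a|-CY .
\]
By \eqref{mom} we have $\int a^2d\mu_\nu\le\eta/d_1\le C\sigma_1^2$, and by \eqref{LQ} we have $\int Y\,d\mu_\nu\le C$. So \eqref{stat} gives
\[
\sigma_1^2R^{-1/2}\,\mu_\nu(E<R)\le C|\sigma_1| .
\]
The set $\{E<R\}$ is open in $H^6$, so this bound passes to $\mu$.
\end{proof}

\end{document}
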